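\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Galois orbits and Brill--Noether statistics]{Galois orbits on curves and Brill--Noether statistics over a finite field}
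\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14G15; Secondary 14H51, 11G20, 14N05}
\keywords{linear system, Galois orbit, finite fields, special divisor, gonality}

\begin{abstract}
Let $X$ be a curve of genus $g$ and gonality $\gamma$ over a fixed finite field. We show that the dimension of the space of sections of a random line bundle on $X$ is distributed like the nullity of a large random matrix, up to an error $O(\gamma^{-c}\log g)$. Thus the Galois orbit of a random point imposes conditions on a complete linear system in the way that random linear equations would. As applications, we count the rational points of Brill--Noether loci of small expected codimension on curves of large gonality, and the determinantal representations of an arbitrary smooth plane curve of large degree.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

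Let $V$ be an $m$-dimensional space of sections of a line bundle on a variety over $\F_q$. Evaluation at an $\F_{q^m}$-point $P$ is an $\F_q$-linear map $V\to\F_{q^m}$, that is, an $m\times m$ matrix. This matrix is invertible exactly when the Galois orbit of $P$ imposes $m$ independent conditions on $V$. When $V$ is the space of degree $d$ forms on $\mathbb P^n$, Asgarli, Ghioca and Reichstein~\cite{AGR} proved that some $P$ has this property if $q>2$. Asgarli, Love and Yip~\cite{ALY} settled the case $q=2$. They also conjectured that the proportion of such $P$ tends, as $n,d\to\infty$, to $\prod_{i\ge1}(1-q^{-i})$, the probability that a large random matrix is invertible~\cite[Conjecture 8.2]{ALY}. Behind these statements lies a general problem.

\begin{question}\label{q:main}
On which varieties does a random Galois orbit behave like a random system of linear equations?
\end{question}

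Let $X$ be a curve over $\F_q$, always assumed smooth, projective and geometrically connected, and let $V=H^0(M)$. The sections vanishing at a closed point $P$ form the space $H^0(M-P)$, and $M-P$ is close to a uniformly random line bundle when $\deg P$ is large. For curves, Question~\ref{q:main} is therefore the problem of counting rational points on Brill--Noether loci, with $q$ fixed and the genus growing. Our main result says that the only obstruction to random behavior is a map to $\mathbb P^1$ of very small degree.

We write $\Pic^d$ for the finite set of classes of line bundles of degree $d$ on $X$, and $J=\Pic^0$. The \emph{gonality} of $X$ is the least degree of a non-constant morphism $X\to\mathbb P^1$ over $\F_q$. For integers $a,b\ge0$, set
\[
(a)_q=\prod_{i=1}^a(1-q^{-i}),\qquad p(a,b)=q^{-ab}\,\frac{(\infty)_q}{(a)_q\,(b)_q}.
\]
Thus $p(a,b)$ is the limit, as $u\to\infty$, of the probability that a random linear map $\F_q^{u+a}\to\F_q^{u+b}$ has a kernel of dimension $a$.

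\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $X$ be a curve of genus $g\ge2$ and gonality $\gamma$ over any finite field $\F_q$. Then for all integers $a,b\ge0$,
\[
\frac{\#\{L\in\Pic^{g-1+a-b}\,:\,h^0(L)=a\}}{|J|}=p(a,b)+O\Big(\frac{\log g}{\gamma^{c}}\Big).
\]
The implied constant depends only on $q$.
\end{theorem}

Note that there is no averaging over $X$, and no assumption that $X$ is general or that $q$ is large. The error tends to $0$ once $\gamma$ exceeds a fixed power of $\log g$. This is the case for smooth plane curves of degree $d\to\infty$, where $\gamma\ge d-1$ by Noether's theorem~\cite{Har}. It is also the case for every asymptotically good family, since $\gamma\ge\#X(\F_{q^i})/(q^i+1)$ for all $i$. Theorem~\ref{thm:main} has the following consequences.

\begin{theorem}\label{thm:appl}
Let $X$, $g$, $\gamma$ and $c$ be as in Theorem~\ref{thm:main}.

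\smallskip
(a) Let $M$ be a line bundle with $h^0(M)=m\ge3g$, and let $r\ge3g$. The proportion of points $P\in X(\F_{q^r})$ whose Galois orbit imposes $\min(m,r)$ conditions on $H^0(M)$ is
\[
\prod_{i>|m-r|}(1-q^{-i})+O(\gamma^{-c}\log g).
\]

(b) Assume $\gamma\ge(\log g)^{2/c}$. Let $r\ge0$ and $g-d+r\ge0$, with $q^{(r+1)(g-d+r)}\le\gamma^{c/4}$. Then the number of complete linear systems of degree $d$ and dimension $r$ on $X$ defined over $\F_q$ is
\[
\big(1+O(\gamma^{-c/4})\big)\,p(r+1,g-d+r)\,|J|.
\]

(c) Assume $X$ is a smooth plane curve of degree $d$. Then the number of equivalence classes of representations of $X$ as the determinant of a $d\times d$ matrix of linear forms over $\F_q$ is $\big((\infty)_q+O(d^{-c/2})\big)|J|$.
\end{theorem}

The closest earlier result is due to Shende and Tsimerman~\cite{ST}, who found the limiting distribution of $h^0$ on hyperelliptic curves. There the proportion of $L\in\Pic^{g-1}$ without sections tends to $1-1/q$ rather than to $(\infty)_q$, so the error in Theorem~\ref{thm:main} must involve $\gamma$. Their theorem is a function field form of Duke's theorem. The higher rank versions of Duke's theorem in~\cite{ELMV,OAI} concern number fields of fixed degree, whereas the degree is unbounded in our setting. For arbitrary curves, the results we know of are inequalities. Ballet and Le Brigand~\cite{BL} showed that some $L\in\Pic^{g-1}$ has no sections if $q\ge4$ and $g\ge2$. Ballet, Ritzenthaler and Rolland~\cite{BRR} bounded the number of line bundles without sections from below. Khuri-Makdisi~\cite{KM} bounded the number of points of Brill--Noether loci from above, with constants exponential in $g$.

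We do not know whether the factor $\log g$ in Theorem~\ref{thm:main} can be removed, and we have not tried to optimize $c$. Our proof uses translations of the Jacobian, and says nothing about the conjecture of~\cite{ALY} on $\mathbb P^n$.

The paper is organized as follows. Section~\ref{sect:elem} collects standard estimates. In Section~\ref{sect:many} we treat curves with many rational points. The plan for the general case is explained in Section~\ref{sect:strategy} and carried out in Sections~\ref{sect:values}--\ref{sect:conclusion}. Theorem~\ref{thm:appl} is deduced in Section~\ref{sect:appl}.

\section{Elementary bounds}\label{sect:elem}

From now on $q$ is fixed, implied constants depend only on $q$, and $g$ is large in terms of $q$. The symbol $o(1)$ refers to $g\to\infty$. Set
\[
k=\lceil100\log_qg\rceil ,
\]
and call a quantity \emph{negligible} if it is $O(g^{-40})$. Let $K$ be the function field of $X$ and $\omega$ its canonical bundle. We write tensor products of line bundles additively. A \emph{place} is a closed point $P$ of $X$, and $\F_P$ is its residue field. By the Weil bound, the number of places of degree $\ell\ge k$ lies between $q^\ell/2\ell$ and $2q^\ell/\ell$.

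Random elements of finite sets are uniform. We write $H$ for Shannon entropy and $\|\mu-\nu\|$ for total variation distance. Pinsker's inequality bounds $\|\mu-\nu\|^2$ by the relative entropy of $\mu$ with respect to $\nu$.

\begin{lemma}\label{lem:first}
Let $j\ge0$. The proportion of $L\in\Pic^{g-1-j}$ with $h^0(L)>0$ is at most $4gq^{-j}$. So is the proportion of $L\in\Pic^{g-1+j}$ with $h^1(L)>0$.
\end{lemma}

\begin{proof}
We may assume $j\le g-1$. Let $E_d$ be the number of effective divisors of degree $d$. An effective divisor of degree $2g-1$ contains at most one place of degree $g+j$. Hence $E_{g-1-j}\,q^{g+j}/4g\le E_{2g-1}\le|J|q^g$. This proves the first assertion, and the second follows by Serre duality.
\end{proof}

For an effective divisor $\fm$, let $\Pic_\fm$ be the group of classes of line bundles with a trivialization along $\fm$. A place $P$ outside $\fm$ defines an element of $\Pic_\fm$, namely $\cO(P)$ trivialized by the section $1$.

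\begin{lemma}\label{lem:mix}
Let $\deg\fm\le g^3$ and $\ell\ge k$, and let $P$ be a random place of degree $\ell$ outside $\fm$.

\smallskip
(a) Let $f$ be a function from $\Pic^d_\fm$ to a Euclidean space, and $M\in\Pic_\fm^{d\mp\ell}$ be random. Then $\E_M|\E_Pf(M\pm P)-\E f|^2\le g^7q^{-\ell}\Var f$.

\smallskip
(b) Let $\Sigma\subset\Pic_\fm^d$ have density $\sigma>0$. The proportion of $M\in\Pic_\fm^{d+\ell}$ such that $M-P\notin\Sigma$ for every $P$ is at most $g^7q^{-\ell}/\sigma$.

\smallskip
(c) If $\sigma\le1/4$, then at most $16g^7q^{-\ell}|\Sigma|$ classes $M$ satisfy $M-P\in\Sigma$ for at least half of all $P$.
\end{lemma}

\begin{proof}
Let $\chi$ be a unitary character of $\Pic_\fm$ which is non-trivial on $\Pic^0_\fm$. Its $L$-function is a polynomial of degree at most $2g-2+\deg\fm$ whose inverse roots have modulus at most $\sqrt q$; this is Weil's theorem, see~\cite[Chapter 9]{Ros}. Thus $\E_P\chi(P)=O(g^3q^{-\ell/2})$, and (a) follows from Parseval's identity. For (b) and (c), apply (a) to the indicator function of $\Sigma$.
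\end{proof}

\begin{lemma}\label{lem:matrix}
Let $a\ge0$ and $b=a+u-v\ge0$. A random linear map $\F_q^v\to\F_q^u$ has nullity $a$ with probability $p(a,b)+O(q^{-\min(u,v)})$.
\end{lemma}

\begin{proof}
This is clear for $a>v$. For $a\le v$, the usual count of matrices of given rank shows that the probability is $q^{-ab}(u)_q(v)_q/\big((a)_q(b)_q(v-a)_q\big)$. This differs from $p(a,b)$ by $O(q^{-ab-(v-a)})$, and $ab+v-a\ge\min(u,v)$.
\end{proof}

If $|a-b|>k/2$, then Theorem~\ref{thm:main} holds with a negligible error. Indeed, by Lemma~\ref{lem:first}, the proportion in question and $p(a,b)$ are both negligibly close to $1$ if $ab=0$, and both negligible otherwise. Since $X$ has a divisor of degree $1$, Riemann--Roch gives $\gamma\le g+1$, so negligible errors are acceptable. We assume from now on that $|a-b|\le k/2$.

\section{The case of curves with many rational points}\label{sect:many}

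Here a short variance argument suffices. We will need the result in the general case as well.

\begin{proposition}\label{prop:many}
If $N=\#X(\F_q)\ge1$, then Theorem~\ref{thm:main} holds with error $O(k/\sqrt N)$.
\end{proposition}

\begin{proof}
We first claim that for $|d-g|\le2k$,
\begin{equation}\label{e.Ed}
E_d=\frac{|J|\,q^{d+1-g}}{q-1}\big(1+O(g^{-40})\big);
\end{equation}
compare~\cite{TV}. Write $\sum E_dt^d=\mathcal L(t)/((1-t)(1-qt))$ and $x=q^{-1/4}$. We have $\log\mathcal L(t)=\sum c_it^i/i$, where $c_i=\#X(\F_{q^i})-q^i-1\ge-\min(q^i+1,2gq^{i/2})$. On the circle $|t|=x^3$ this gives the first inequality in
\[
|\mathcal L(t)|\le e^{O(\sqrt g)}\mathcal L(x^3)\le e^{O(\sqrt g)}\Big(\frac{1+x}{1+x^2}\Big)^{2g}\mathcal L(1/q).
\]
The second holds factor by factor, because the inverse roots of $\mathcal L$ have modulus $\sqrt q$. Apply Cauchy's formula on this circle. Since $\mathcal L(1/q)=q^{-g}|J|$, the pole at $1/q$ contributes the main term of~\eqref{e.Ed}. The relative error is exponentially small, because $x(1+x)^2<(1+x^2)^2$.

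Let $d=g-1+n$ with $|n|\le k$. For a random effective divisor $D$ of degree $d$, let $f(D)$ be the fraction of the rational points that occur in $D$. Then $\E f=E_{d-1}/E_d$ and $\E f^2\le1/N+E_{d-2}/E_d$. Hence $\E|f-1/q|=O(N^{-1/2})$.

Now take random $L\in\Pic^d$ and $P\in X(\F_q)$. Let $p_n(i)$ be the probability that $h^0(L)=i$, and $\beta_n(i)$ the probability that $h^0(L)=h^0(L-P)=i$. Sum $f(D)-1/q$ over all $D$ with $h^0(D)=i$, and multiply by $(q-1)/|J|$. We obtain
\[
\beta_n(i)(q^i-1)+(p_n(i)-\beta_n(i))(q^{i-1}-1)-p_n(i)\frac{q^i-1}{q}=O(q^nN^{-1/2}),
\]
that is, $\beta_n(i)=q^{-i}p_n(i)+O(q^{n-i}N^{-1/2})$. Only $i\ge n$ occurs. Thus, up to $O(N^{-1/2})$ in total variation, $p_{n-1}$ arises from $p_n$ by keeping $i$ with probability $q^{-i}$ and lowering it by $1$ otherwise. This is how the nullity of a matrix changes when a random row is added. By Lemma~\ref{lem:first}, $1-p_k(k)$ is negligible. So $p_{a-b}$ is within $O(k/\sqrt N)$ of the law of the nullity of a random map $\F_q^k\to\F_q^{k-a+b}$, and Lemma~\ref{lem:matrix} applies.
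\end{proof}

\section{Proof strategy for Theorem~\ref{thm:main} in the general case}\label{sect:strategy}

In general $X$ may have no places of degree below $\log_qg$. Then conditions can only be imposed in large blocks, and the argument above breaks down. We argue in the opposite direction. Throughout Sections~\ref{sect:strategy}--\ref{sect:conclusion}, let $\eta$ be the absolute value of the error in Theorem~\ref{thm:main} for the given $a$ and $b$, and assume $\eta>0$. Call a quantity \emph{moderate} if it is at most $(k/\eta)^C$ for an absolute constant $C$. Theorem~\ref{thm:main} amounts to the assertion that
\begin{equation}\label{e.goal}
\gamma\text{ is moderate.}
\end{equation}
Since $\gamma\le g+1$, we may assume that $k/\eta\le g^{c_0}$ for a small absolute constant $c_0$. Then each of the finitely many moderate quantities below is at most $g$. By Proposition~\ref{prop:many}, $\#X(\F_q)$ is moderate.

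The first step shows that the sections of many line bundles take few values.

\begin{proposition}\label{prop:values}
Let $w=k+1+a-b$. There is a moderate integer $u\ge k^3$ such that, with $T_0=w+uk$, one can find
\begin{itemize}
\item a subset $\cS_0\subset\Pic^{g-1+T_0}$ of density at least $q^{-3T_0^2}$,
\item a basis $s(M)$ of $H^0(M)$, consisting of $T_0$ sections, for each $M\in\cS_0$, and
\item a set $Y_R\subset\F_R^{T_0}$ with $|Y_R|\le e^{u/50}$ for each place $R$ of degree $k+1$,
\end{itemize}
with the following property. For each $M\in\cS_0$ and at least half of all $R$, the value of $s(M)$ at $R$ lies in $Y_R$ for some trivialization of $M|_R$.
\end{proposition}

The second step turns this into algebraic identities. Let $F=F_1/F_2$, where $F_1$ and $F_2$ are forms over $\F_q$ of degrees $j$ and $j-1$ in $T$ variables. If $\sigma\in H^0(M)^T$ and $F_2(\sigma)\ne0$, then $F(\sigma)$ is a rational section of $M$. Whenever we write $F(\sigma)$, it is understood that $F_2(\sigma)\neq0$.

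\begin{proposition}\label{prop:formula}
There are moderate integers $j$ and $T<T_1$, with $T_1>k$, such that the following holds. For all but $4g$ places $Q$ of degree $k$ there is a quotient $F_Q$ as above such that, for every $T'\ge T_1$, all but a negligible proportion of $M\in\Pic^{g-1+T'}$ satisfy
\begin{equation}\tag{$\star_Q$}
H^0(M+Q)\setminus H^0(M)\ \subset\ \{F_Q(\sigma)+v\,:\,\sigma\in H^0(M)^T,\ v\in H^0(M)\}.
\end{equation}
\end{proposition}

To see what these statements mean, suppose $X$ has a function $z$ of small degree. Then $z$ is a ratio of two sections of $M$, and new sections are obtained by taking linear combinations of old ones over $\F_q(z)$. In the last step we recover such a function from the formulas $F_Q$. We apply the formulas belonging to one line bundle to the sections of another. The resulting rational sections have few poles, and their poles sweep out a correspondence of small degree on $X\times X$. In the example this is the curve $z(x)=z(x')$.

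\section{Proof of Proposition~\ref{prop:values}}\label{sect:values}

We show that any randomness left in the value of a new section at a new place would force the random matrix law. The argument is in the spirit of the high entropy method of Einsiedler and Katok~\cite{EK}.

In this section line bundles are \emph{framed}, that is, trivialized at all places of degrees $k$ and $k+1$. We frame $\cO(P)$ by the section $1$ away from $P$, and arbitrarily at $P$. For a set $I$ of such places, let $W(M,I)$ be the evaluation map $H^0(M)\to\bigoplus_{P\in I}\F_P$, taken up to isomorphism of its source. Clearly
\begin{equation}\label{e.determine}
W(M,I\cup P)\text{ determines both }W(M,I)\text{ and }W(M-P,I).
\end{equation}

Fix a place $R$ of degree $k+1$. All other places in this section have degree $k$. For $Q\notin I$, set
\[
\partial(M,I,Q)=\big(W(M,I\cup R),\,W(M+Q,I\cup Q)\big),\qquad G_Q=\Hom_{\F_q}(\F_Q,\F_R).
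\]
Call $(M,I)$ \emph{non-degenerate} if $h^1(M)=0$ and $W(M,I)$ is injective. This depends only on $W(M,I)$ and $\deg M$. Suppose $(M,I)$ is non-degenerate, and $M'$ has the same degree and the same $\partial$ as $M$. There is a unique isomorphism $\iota\colon H^0(M+Q)\to H^0(M'+Q)$ preserving values on $I\cup Q$. On $H^0(M)$ it also preserves values at $R$. So $s\mapsto s(R)-(\iota s)(R)$ factors through $H^0(M+Q)/H^0(M)=\F_Q$, and defines an element
\[
\delta(M,M')\in G_Q .
\]
We have $\delta(M,M'')=\delta(M,M')+\delta(M',M'')$. Moreover, $\delta$ is unchanged under the two operations in~\eqref{e.determine}, as long as the pairs remain non-degenerate.

Let $\nu(M,I,Q)$ be the law of $\delta(M',M'')$, where $M'$ and $M''$ are independent and random among the framed bundles with the same degree and the same $\partial$ as $M$. If $(M,I)$ is degenerate, let it be the point mass at $0$.

Now let $L$ be a random framed bundle of degree $g-1+w$, and note that $k/2<w\le2k$. Let $Q$ and $P_i$, for $0<|i|\le g$, be random distinct places. All entropies and conditional laws below are also conditional on these places. For $u\ge1$ and $v\ge3$, set
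\[
M_u=L+P_1+\dots+P_u,\qquad I_{u,v}=\{P_1,\dots,P_u,P_{-1},\dots,P_{-v}\}.
\]
By Lemma~\ref{lem:first}, $(M_1,I_{1,3})$ is non-degenerate outside an event of negligible probability, and then so is every $(M_u,I_{u,v})$. For each value of $\partial(M_1,I_{1,3},Q)$ choose a bundle $M^\circ$ realizing it, and set $\theta_Q=\delta(M_1,M^\circ)$. In the degenerate case set $\theta_Q=0$. Let $\mu_{u,v}$ be the conditional law of $\theta_Q$ given $\partial(M_u,I_{u,v},Q)$, and let $e(u,v)=\E H(\mu_{u,v})$. If $(M_1,I_{1,3})$ is non-degenerate, then
\begin{equation}\label{e.nu}
\nu(M_u,I_{u,v},Q)\text{ is the law of the difference of two independent samples of }\mu_{u,v}.
\end{equation}
By~\eqref{e.determine}, $e(u,v)$ is non-increasing in both variables. It is at most $\log|G_Q|=O(k^2)$.

\begin{lemma}\label{lem:noise}
There is a moderate $N_0$, independent of $R$, with $e(N_0,N_0)=O(1/k)$.
\end{lemma}

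\begin{proof}
Set $\varepsilon=\eta^4k^{-48}$ and $N_0=\lceil k^{11}/\varepsilon\rceil$. By the pigeonhole principle there is an $N$ with $4\le N\le N_0$ such that
\begin{equation}\label{e.plateau}
e(N-1,N-1)-e(N',N')\le\varepsilon,\qquad\text{where }N'=N+k^8 .
\end{equation}
Write $M=M_N$ and $I=I_{N,N}$. Let $\bar\nu(I,Q)$ be the average of $\nu(M,I,Q)$ over $L$, and let $\kappa(I,Q)$ be the mass which $\bar\nu(I,Q)$ gives to $G_Q\setminus0$.

\smallskip
\emph{Step 1: $\E\|\nu(M,I,Q)-\bar\nu(I,Q)\|=O(\varepsilon^{1/4})$.}
By~\eqref{e.plateau} and Pinsker's inequality, both $\mu_{N,N}$ and $\mu_{N+1,N-1}$ are at expected distance at most $\sqrt\varepsilon$ from $\mu_{N+1,N}$. Let $P=P_{N+1}$. The tuple $(M+P,I,P,Q)$ has the same law as $(M_{N+1},I_{N+1,N-1},P_{-N},Q)$. So by~\eqref{e.nu}, both $\nu(M,I,Q)$ and $\nu(M+P,I,Q)$ are at expected distance $O(\sqrt\varepsilon)$ from $\nu(M+P,I\cup P,Q)$.

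For fixed $I$ and $Q$, let $f(\cdot)=\sqrt{\nu(\cdot,I,Q)}$, a unit vector in $\ell^2(G_Q)$. It is a function on $\Pic_\fm$, where $\fm$ is the sum of $Q$, $R$ and the places in $I$. Probability measures satisfy
\[
\tfrac12|\sqrt\alpha-\sqrt\beta|^2\le\|\alpha-\beta\|\le|\sqrt\alpha-\sqrt\beta| .
\]
Hence $\E|f(M)-f(M+P)|^2=O(\sqrt\varepsilon)$. By Lemma~\ref{lem:mix}(a), the variance of $\E_Pf(M+P)$ is negligible. So the variance of $f(M)$, averaged over $I$ and $Q$, is $O(\sqrt\varepsilon)$. Comparing two independent copies of $M$ gives the claim.

\smallskip
\emph{Step 2: every non-trivial character $\chi$ of $G_Q$ satisfies $1-\widehat{\bar\nu}(\chi)\gg\kappa/k^2$.}
The Fourier coefficient is real, because $\bar\nu$ is symmetric. Changing the framings at $Q$ and $R$ shows that $\bar\nu$ is invariant under $\F_Q^*\times\F_R^*$. Since $k$ and $k+1$ are coprime, $\F_Q\otimes\F_R$ is a field, and $G_Q$ is a line over it. The common kernel of the translates of $\chi$ is a proper subspace of this line, hence zero. So some $O(k^2)$ translates already have zero common kernel. Each of them differs from $1$ on a set of $\bar\nu$-mass $O(1-\widehat{\bar\nu}(\chi))$, and the claim follows.

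\smallskip
\emph{Step 3: $\E\kappa(I,Q)\le k^{-3}$.}
Assume the contrary. For $1\le i\le k^8$ set $Q_i=P_{N+i}$. Let $\theta_i$, $\mu_i$, $\nu_i$, $\bar\nu_i$ and $\kappa_i$ be the objects $\theta_Q$, $\mu_{N,N}$, $\nu(M,I,Q)$, $\bar\nu(I,Q)$ and $\kappa(I,Q)$ for $Q=Q_i$. Let
\[
Z=\big(W(M_{N'},I_{N',N'}),\,W(M,I\cup R)\big).
\]
By~\eqref{e.determine}, $Z$ determines each $\partial(M,I,Q_i)$. In turn, $(Z,\theta_1,\dots,\theta_{i-1})$ is determined by $\partial(M_{N'}-Q_i,I_{N',N'}\setminus Q_i,Q_i)$. Let $\mu$ be the joint law of the $\theta_i$ given $Z$. Its expected relative entropy with respect to $\prod\mu_i$ is
\[
\sum_i\big(e(N,N)-H(\theta_i\mid Z,\theta_1,\dots,\theta_{i-1})\big)\le k^8\big(e(N,N)-e(N'-1,N')\big)\le k^8\varepsilon .
\]
Together with Step 1, this shows that
\[
\rho=\Big\|\mu-\prod\mu_i\Big\|+\sum_i\|\nu_i-\bar\nu_i\|
\]
has expectation $O(\eta k^{-4})$. By our assumption, $\sum\kappa_i\ge k^5/2$ with probability at least $k^{-3}/2$. We may therefore fix all the places so that $\sum\kappa_i\ge k^5/2$ and $\E_L\rho=O(\eta/k)$.

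Let $L_1=M_{N'}-P_{-1}-\dots-P_{-N'}$ and $U=H^0(L_1)$. The bundle $L_1$ is uniform of degree $g-1+w$. By Lemma~\ref{lem:first}, the following conditions on $Z$ hold with probability $1-O(\eta/k)$:
\begin{itemize}
\item $\rho\le1$, the pair $(M_1,I_{1,3})$ is non-degenerate, and $\dim U=w$;
\item no non-zero element of $U$ vanishes at three of the $Q_i$.
\end{itemize}
Fix such a $Z$, and identify $U$ with its image under $W(M_{N'},I_{N',N'})$. The space $H^0(M_{N'})$ is the sum of $H^0(M)$ and the $H^0(M_1+Q_i)$. So evaluation $U\to\F_R$ is the sum of a map determined by $Z$ and of $\sum_i\theta_i\circ\mathrm{ev}_{Q_i}$.

A non-trivial character of $\Hom(U,\F_R)$ induces characters $\chi_i$ of the groups $G_{Q_i}$, of which at most two are trivial. If the $\theta_i$ had law $\prod\mu_i$, then by~\eqref{e.nu} and Step 2 the corresponding Fourier coefficient of the evaluation map would have squared modulus
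\[
\prod_i\widehat{\nu_i}(\chi_i)\le\exp\Big(2\rho-\sum_i\big(1-\widehat{\bar\nu_i}(\chi_i)\big)\Big)\le\exp(-c_1k^3),
\]
where $c_1>0$ depends only on $q$. There are only $q^{O(k^2)}$ characters. Hence, given $Z$, the map $U\to\F_R$ is within $\rho+O(\eta/k)$ of uniform. Its kernel is $H^0(L_1-R)$, and $L_1-R$ is uniform of degree $g-1+a-b$. Lemma~\ref{lem:matrix} now gives $\eta=O(\eta/k)$, a contradiction.

\smallskip
By Step 3 and~\eqref{e.nu}, the mass of $\mu_{N,N}$ outside its largest atom has expectation at most $k^{-3}$. Fano's inequality gives $e(N_0,N_0)\le e(N,N)=O(1/k)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:values}]
Take $u=k^3N_0$ and $Z=W(M_u,I_{u,N_0})$. Suppose $(M_1,I_{1,3})$ is non-degenerate. Then $Z$ is a subspace of dimension $T_0$ in $\F_q^{(u+N_0)k}$, so it takes at most $q^{2T_0^2}$ values. Fixing a basis of each such subspace gives a basis $s$ of $H^0(M_u)$. Let $y_R=s(R)$, and set $y_R=0$ in the degenerate case. The vector $y_R$ is determined by $Z$, the evaluation map $H^0(M_{N_0})\to\F_R$, and the $\theta_{P_i}$ for $N_0<i\le u$. Hence
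\[
H(y_R\mid Z)\le O(N_0k^2)+u\,e(N_0,N_0)=O(u/k).
\]
This holds for every $R$, so we can fix the places $P_i$ such that it holds on average over $R$. Let $Y_R(Z)$ be the set of values of $y_R$ of conditional probability at least $e^{-u/50}$. By Markov's inequality, $y_R\in Y_R(Z)$ with probability $1-O(1/k)$. So at least half of all framed $M_u$ are in the non-degenerate case and satisfy $y_R\in Y_R(Z)$ for at least half of all $R$. Among these, keep those with the most frequent value of $Z$, and choose one framing for each line bundle that occurs.
\end{proof}

\section{Proof of Proposition~\ref{prop:formula}}\label{sect:formula}

A \emph{system of rank $T$} is a non-empty set $\cS\subset\Pic^{g-1+T}$, together with a $T$-tuple $s(M)$ of linearly independent sections of each $M\in\cS$. Let $V_j(\cS)$ be the space of forms of degree $j$ in $T$ variables over $\F_q$, modulo those which vanish on every $s(M)$. As for any homogeneous ideal,
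\begin{equation}\label{e.hilbert}
j\dim V_j(\cS)\le(j+T-1)\dim V_{j-1}(\cS).
\end{equation}
Indeed, consider the monomials outside an initial ideal. Count the pairs consisting of such a monomial $x^\alpha$ of degree $j$ and a variable $x_i$, with weight $\alpha_i$. The total is the left side. Grouping the pairs by $x^\alpha/x_i$ bounds it by the right side.

Set $j=100T_0$. Let $\lambda(\cS)=T_0^{-3}\log(|J|/|\cS|)$, and let $\Lambda(T)$ be the minimum of
\[
\log\dim V_j(\cS)+\lambda(\cS)
\]
over all systems of rank $T$. Taking $\cS=\Pic^{g-1+T}$ shows that $0\le\Lambda(T)\le T\log(j+1)$.

We bound $\Lambda(T_0)$ by the polynomial method, as in Walsh's work on the inverse sieve problem~\cite{Wal}. Suppose a form $F$ of degree $j$ vanishes on all the sets $Y_R$ of Proposition~\ref{prop:values}. For $M\in\cS_0$, the section $F(s(M))$ then vanishes on a divisor of degree at least $q^{k+1}/4>j\deg M$, so it is zero. Thus $\dim V_j(\cS_0)\le\sum_R(k+1)|Y_R|\le2q^{k+1}e^{u/50}$, and $\Lambda(T_0)\le0.03u$. Since $T_0=w+uk$, there is a $T$ with $w\le T\le T_0-k$ and
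\begin{equation}\label{e.Lambda}
\Lambda(T+k)\le\Lambda(T)+0.03 .
\end{equation}
Let $\cS$ attain $\Lambda(T+k)$, and set $D=\dim V_j(\cS)$. Note that $\log(|J|/|\cS|)$ is moderate.

For all but $4g$ places $Q$ of degree $k$, the tuple $s(M)$ is non-zero at $Q$ for at least half of all $M\in\cS$. Fix such a $Q$. Evaluation at $Q$ is a map $\F_q^{T+k}\to M|_Q$. Its kernel is the same proper subspace for all $M$ in some $\cS'\subset\cS$ with $|\cS'|\ge\frac12q^{-kT_0}|\cS|$. After one linear change of variables, $s_1,\dots,s_T$ vanish at $Q$ and $s_{T+1}$ does not, for all $M\in\cS'$.

For $\cS''\subset\cS'$, let $\bar\cS''$ be the system of rank $T$ formed by the bundles $M-Q$ and the sections $s_1,\dots,s_T$. If $|\cS''|\ge|\cS'|/2$, then $\lambda(\bar\cS'')\le\lambda(\cS)+0.01$. In that case~\eqref{e.Lambda} and~\eqref{e.hilbert} give
\begin{equation}\label{e.big}
\dim V_j(\bar\cS'')\ge e^{-0.04}D\ge0.96D,\qquad\dim V_{j-1}(\bar\cS'')\ge0.95D .
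\end{equation}
Let $\mathcal D$ be the kernel of multiplication by the variable $x_{T+1}$,
\[
V_{j-1}(\bar\cS')\longrightarrow V_j(\cS')/V_j(\bar\cS').
\]
By~\eqref{e.big}, $\mathcal D$ has codimension at most $0.04D$. Let $\cS''$ consist of those $M\in\cS'$ on which all of $\mathcal D$ vanishes. Then $\dim V_{j-1}(\bar\cS'')\le0.04D$, so $|\cS''|<|\cS'|/2$ by~\eqref{e.big}. A random element of $\mathcal D$ is non-zero at a given $M\notin\cS''$ with probability at least $1/2$. Hence some $F_2\in\mathcal D$ is non-zero on at least a quarter of $\cS'$. By the definition of $\mathcal D$, there is a form $F_1$ in $x_1,\dots,x_T$ with $x_{T+1}F_2=F_1$ on $\cS'$. Set $F_Q=F_1/F_2$.

We have found a moderate integer $t$, independent of $Q$, such that a proportion at least $q^{-t}$ of all $M\in\Pic^{g-1+T}$ admit a $\sigma\in H^0(M)^T$ with $F_Q(\sigma)\in H^0(M+Q)\setminus H^0(M)$. Fix a uniformizer at $Q$. For $y\in\F_Q^*$, let $\Sigma_y\subset\Pic_Q^{g-1+T}$ consist of the classes for which some such $F_Q(\sigma)$ has residue $y$. Since we are free to rescale the trivialization, $\Sigma_y$ has density at least $q^{-t-k}$.

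Set $T_1=T+t+3k$ and let $T'\ge T_1$. By Lemma~\ref{lem:mix}(b), for all but a proportion $g^7q^{-k}$ of $M\in\Pic_Q^{g-1+T'}$ and for every $y$, there is a place $A\ne Q$ with $M-A\in\Sigma_y$. As $H^0(M-A)\subset H^0(M)$, such an $M$ satisfies $(\star_Q)$. \qed

\section{Geometric bounds}\label{sect:geom}

The three lemmas of this section are independent of Sections~\ref{sect:values} and~\ref{sect:formula}. The \emph{bidegree} of a divisor $\Gamma$ on $X\times X$ is the pair $(d_1,d_2)$ of its intersection numbers with the geometric fibers of the two projections. By the Hodge index theorem, the projection $\Gamma^0$ of $\Gamma$ orthogonal to the fibers satisfies $(\Gamma^0)^2=\Gamma^2-2d_1d_2\le0$. Poles are counted geometrically and with multiplicity.

The first lemma adapts the Berlekamp--Welch argument used in low degree testing~\cite{AS}.

\begin{lemma}\label{lem:glue}
Let $\mathcal N=N_1\boxtimes N_2$ with $g\le\deg N_i\le2g$, and let $r\le g$. For all places $R$ and $Q$ of degree $k$, let $\psi_R$ and $\phi_Q$ be rational sections of $\mathcal N$ on $R\times X$ and $X\times Q$, each with at most $r$ poles. Suppose that they are regular and equal on $R\times Q$ for all but a fraction $10^{-3}$ of the pairs $(R,Q)$. Then there is a rational section $\Psi$ of $\mathcal N$ which restricts to $\psi_R$ for at least half of all $R$, and whose polar divisor has bidegree at most $(r,r)$.
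\end{lemma}

\begin{proof}
Let $n=g^2$. By averaging, there are distinct $Q_1,\dots,Q_n$ such that for $99\%$ of all $R$ agreement fails for at most $n/10$ of the $Q_i$. Call these $R$ good. Fix a line bundle $D$ of degree $\lceil nk/5\rceil$, and trivialize $N_1$ generically by a global section. Consider the $nk$ linear equations over $K$
\[
t|_{Q_i}=\phi_{Q_i}\,h|_{Q_i}\quad(1\le i\le n),\qquad h\in K\otimes H^0(D),\quad t\in K\otimes H^0(N_2+D).
\]
The poles of all coefficients are bounded by one divisor of degree at most $g^4$. So the poles of all minors are bounded by one divisor $E$ of degree at most $g^7$.

At a good $R$ outside $E$ the system has a non-zero solution. Indeed, by Riemann--Roch we can take $h\ne0$ vanishing on the sum of the polar divisor of $\psi_R$ and the exceptional $Q_i$, and $t=h\psi_R$. Hence the maximal minors vanish identically. By Cramer's rule there is a non-zero solution $(h,t)$ over $K$ with poles bounded by $E$. Here $h\ne0$, because $\deg(N_2+D)<nk$. We regard $h$ and $t$ as sections of $\cO(E)\boxtimes D$ and of its twist by $\mathcal N$, and set $\Psi=t/h$.

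For good $R$, the rational section $t-h\psi_R$ on $R\times X$ has at least $0.9nk$ zeros and at most $r$ poles, so it vanishes. For $99\%$ of all $Q$, it follows that $t-h\phi_Q$ vanishes on $R\times Q$ for most $R$, and hence on $X\times Q$. Thus $\Psi$ restricts to $\psi_R$ and to $\phi_Q$ for at least $98\%$ of all $R$ and $Q$.

We may assume $\Psi\ne0$. Its polar divisor $\Gamma$ has bidegree at most $(g^7,g^7)$. So $\Gamma$ meets the zero divisor in at most $\Gamma\cdot(\Gamma+\mathcal N)\le3g^{14}$ points. On a fiber which avoids these points and is not contained in $\Gamma$, the polar divisor of the restriction of $\Psi$ is the restriction of $\Gamma$. Choosing such fibers among the above $R\times X$ and $X\times Q$ bounds the bidegree by $(r,r)$.
\end{proof}

The next lemma is a variant of Mumford's gap principle~\cite{Mum}.

\begin{lemma}\label{lem:count}
Let $r$ be moderate. Then there are at most $q^t$ effective divisors of bidegree at most $(r,r)$ on $X\times X$, where $t$ is moderate.
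\end{lemma}

\begin{proof}
Such a divisor is a sum of at most $2r$ prime divisors, so it suffices to count prime divisors. There are $O(gq^r)$ fibers among them. Fix a place $P$ of degree $\ell=2r^2+k$. Each of the other prime divisors meets $P\times X$ in a closed point of degree between $\ell$ and $r\ell$. There are $O(g^2q^{2r\ell})$ such points.

Suppose distinct prime divisors $\Gamma_1,\dots,\Gamma_n$ pass through one of them. For $i\ne i'$ we have $\Gamma_i\cdot\Gamma_{i'}\ge\ell$, so $\Gamma_i^0\cdot\Gamma_{i'}^0\ge\ell-2r^2\ge1$. Each $\Gamma_i$ is geometrically reduced with at most $r$ geometric components. Adjunction gives $\Gamma_i^2\ge-2r-2r(2g-2)$, so $(\Gamma_i^0)^2\ge-6g^2$. Now $0\ge(\sum\Gamma_i^0)^2\ge n(n-1)-6g^2n$. Thus $n\le6g^2+1$.
\end{proof}

The last lemma produces the map to $\mathbb P^1$. It rests on a vanishing statement for a typical twist of a vector bundle, of the kind studied by Raynaud~\cite{Ray} over algebraically closed fields.

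\begin{lemma}\label{lem:gon}
Let $n$, $T$ and $t$ be moderate positive integers, and $E\subsetneq K^n$ a $K$-subspace. Let $\Sigma\subset\Pic^{g-1+T}$ have density at least $q^{-t}$. Suppose each $M\in\Sigma$ has $\F_q$-linearly independent sections $s_1,\dots,s_n$ with $(s_1:\dots:s_n)\in\mathbb P(E)$. Then $\gamma\le n(T+t+6nk)$.
\end{lemma}

\begin{proof}
If a proper subspace of $E$ accounts for at least a fraction $1/4n$ of $\Sigma$, replace $E$ by it and shrink $\Sigma$ accordingly. After at most $n$ steps there is no such subspace, and $\Sigma$ has density at least $q^{-t-nk}$. Let $e=\dim E$, and let $\cE\subset\cO^n$ be the subbundle with generic fiber $E$. Each $M\in\Sigma$ gives a section $s$ of $\cE\otimes M$. For $e$ independent random elements $M_i\in\Sigma$, the map $\bigoplus M_i^{-1}\to\cE$ is generically an isomorphism with probability at least $3/4$. As $\cE^*$ is globally generated, we get $0\le\deg\cE^*\le2ng$, and such a map degenerates at no more than $2ng$ places.

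So for all but $8ng$ places $P$ of degree $k$, the map is an isomorphism at $P$ with probability at least $1/2$. Fix such a $P$. Call a line in $\cE|_P$ popular if it is spanned by $s(P)$ for at least a fraction $q^{-ek}/4e$ of $\Sigma$. The probability that one of our $e$ elements gives an unpopular line is at most $1/4$. Hence $\cE|_P$ is a direct sum of $e$ popular lines.

Let $y$ be a non-zero vector in one of these lines. The classes $M\in\Pic_P^{g-1+T}$ for which $\cE\otimes M$ has a section with value $y$ have density at least $q^{-t-4nk}$. Apply Lemma~\ref{lem:mix}(b) with $\ell=t+6nk$ to each $y$. It follows that
\[
H^0(\cE\otimes M)\to(\cE\otimes M)|_P
\]
is surjective for all but a negligible proportion of $M\in\Pic^{g-1+T+\ell}$. Write $M=M_0+P$. Surjectivity says that $h^1(\cE\otimes M_0)=h^1(\cE\otimes M)$. By Serre duality, every section of $\cE^*\otimes(\omega-M_0)$ then vanishes at $P$.

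By averaging, a single $M_0$ of degree $g-1+T+\ell-k$ has this property for at least half of all $P$. A non-zero section would give an invertible subsheaf of $\cE^*$ of degree at least $q^k/4-2g$. This is impossible, since $\cE^*$ is globally generated of degree at most $2ng$. Thus $h^1(\cE\otimes M_0)=0$, and Riemann--Roch gives $\deg\cE^*\le e(T+\ell-k)$.

Since the $s_i$ are independent over $\F_q$, the proper subspace $E$ is not defined over $\F_q$. So some ratio of its Pl\"ucker coordinates is non-constant. These coordinates are sections of $\det\cE^*$, and therefore $\gamma\le\deg\cE^*$.
\end{proof}

\section{Conclusion of the proof of Theorem~\ref{thm:main}}\label{sect:conclusion}

We keep the notation $j$, $T$, $T_1$, $F_Q$ of Proposition~\ref{prop:formula}, and introduce the moderate integers
\begin{gather*}
e_0=TT_1+k,\qquad\ell=e_0+k,\qquad T_2=T_1+\ell,\\
r_0=2e_0+6+\#X(\F_q),\qquad r=kr_0,\qquad m=kT_2^2+2r .
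\end{gather*}

\subsection*{Principal parts}
Fix a place $Q$ for which $F_Q$ is defined. For $M\in\Pic^{g-1+T_1}$ with $h^1(M)=0$, let $\Pi_Q(M)$ be the set of principal parts of the rational sections $F_Q(\sigma)$, $\sigma\in H^0(M)^T$, where we allow the component at one place to be deleted. If $h^1(M)>0$, let $\Pi_Q(M)$ be empty. Each $F_Q(\sigma)$ has at most $j\deg M\le2g^2$ poles, so $|\Pi_Q(M)|\le q^{e_0}$.

\begin{lemma}\label{lem:poles}
All but a negligible proportion of $M\in\Pic^{g-1+T_2}$ have the following property. Suppose a principal part $\pi$ of $M$ lies in $\Pi_Q(M-A)$ for at least half of the places $A$ of degree $\ell$ outside its support. Then $\pi$ has at most $r_0$ poles.
\end{lemma}

\begin{proof}
Let $\fm$ be effective with $r_0<\deg\fm\le2g^2$. A principal part of $M$ with polar divisor $\fm$ is a trivialization of $M+\fm$ along $\fm$. So the pairs $(M,\pi)$ with this polar divisor are classified by $\Pic_\fm$, and $|\cO_\fm^*|/(q-1)$ classes lie above each $M$. We have $|\cO_{iP}^*|\ge q^{i\deg P/2}$ unless $q^{i\deg P}=2$. Hence $|\cO_\fm^*|\ge q^{e_0+3}$, by the choice of $r_0$.

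Let $\Sigma_\fm$ be the set of classes of such pairs with $\deg M=g-1+T_1$ and $\pi\in\Pi_Q(M)$. By the above it has density at most $1/4$, and $\sum_\fm|\Sigma_\fm|\le q^{e_0}|J|$. By Lemma~\ref{lem:mix}(c), the number of exceptional $M$ is at most $16g^7q^{-\ell}\sum_\fm|\Sigma_\fm|\le16g^7q^{-k}|J|$.
\end{proof}

\subsection*{A kernel on $X\times X$}
Fix a place $B$ of degree $T_2$. For $L\in\Pic^{g-1}$, set $M=L+B$ and $M^*=\omega-L+B$. We consider only those $L$ with $h^1(M)=h^1(M^*)=0$; this excludes a negligible proportion. For each of them choose, once and for all, bases $s$ of $H^0(M)$ and $s^*$ of $H^0(M^*)$, and trivializations of the fibers of $M$ and $M^*$ at all places. Let $\Delta$ be the diagonal. Since $H^1(M\boxtimes M^*)=0$, we can also choose
\[
S\in H^0\big(X\times X,(M\boxtimes M^*)(\Delta)\big)
\]
whose restriction to $\Delta$ is $1\in H^0(\cO(2B))$. This is a substitute for the Szeg\H{o} kernel.

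Let $Q$ have degree $k$. In a fixed basis of $\F_Q$, the restriction $S|_{X\times Q}$ has $k$ coordinates in $H^0(M+Q)$. Its residue is a non-zero element of the diagonal factor of $\F_Q\otimes\F_Q$, and such a tensor has rank $k$. Therefore
\begin{equation}\label{e.basis}
\text{the coordinates of }S|_{X\times Q}\text{ form a basis of }H^0(M+Q)/H^0(M).
\end{equation}
If $M$ satisfies $(\star_Q)$, we can write the $i$-th coordinate as $F_Q(\tau_is)+v_is$, where $\tau_i$ and $v_i$ are matrices over $\F_q$ of sizes $T\times T_2$ and $1\times T_2$. Choose these matrices, and call the resulting formula $\mathsf G_Q$. Thus $S|_{X\times Q}=\mathsf G_Q(s)$. In the same way we choose formulas with $S|_{R\times X}=\mathsf G_R^*(s^*)$. We leave a formula undefined when Proposition~\ref{prop:formula} does not provide it.

\subsection*{Comparing two line bundles}
A \emph{sample} of $L$ consists of $m$ independent random places of degree $k$ and one random place of degree $\ell$, the values of $s$ and $s^*$ at these places, and the formulas $\mathsf G$ and $\mathsf G^*$ at those of degree $k$. The logarithm of the number of possible samples is moderate.

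We use the entropy argument known as correlation rounding~\cite{RT}. Let $L$ be random, and let $\xi_1,\xi_2,\dots$ be samples of $L$ at independent places. By symmetry, the conditional mutual information satisfies
\[
I(\xi_{N+1};\xi_{N+2}\mid\xi_1,\dots,\xi_N)=H(\xi_{N+1}\mid\xi_1,\dots,\xi_N)-H(\xi_{N+2}\mid\xi_1,\dots,\xi_{N+1}).
\]
The right side telescopes, so it is at most $1/k$ for some moderate $N\ge1$. Set $Z=(\xi_1,\dots,\xi_N)$. Let $L'$ be a copy of $L$ which is conditionally independent of $L$ given $Z$; we mark the objects attached to $L'$ by primes. Let $\xi$ and $\xi'$ be fresh samples of $L$ and $L'$. By Pinsker's inequality,
\begin{equation}\label{e.transfer}
\text{the laws of }(\xi,\xi')\text{ and }(\xi_{N+1},\xi_{N+2})\text{ are at distance }o(1).
\end{equation}

Let $Q$ be the first place of $\xi$. Let $R=R_1,\dots,R_m$ and $A$ be the places of $\xi'$. Let $Q_1,\dots,Q_m$ be the places of degree $k$ in $\xi_1$. Set
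\[
\phi_Q=\mathsf G_Q(s'),\qquad\psi_R=\mathsf G_R^{*\prime}(s^*).
\]
Using the chosen trivializations, we regard these as rational sections of $M'\boxtimes M^*$ on $X\times Q$ and on $R\times X$. We also use them to identify the fibers of $M^*$ and $M^{*\prime}$ at each $Q_i$.

\begin{lemma}\label{lem:fake}
With probability $1-o(1)$, the sections $\phi_Q$ and $\psi_R$ are defined, and

\smallskip
(a) they are regular and equal on $R\times Q$;

(b) each has at most $r$ poles;

(c) $\psi_R$ is regular and equal to $S'$ on $R\times Q_i$ for all $i\le m$.
\end{lemma}

\begin{proof}
Note that the denominators in our formulas have at most $2g^2$ zeros each, unless they vanish identically. So a random place avoids these zeros outside an event of negligible probability.

(a) Consider the assertion that $\mathsf G_Q(s'(R))$ and $\mathsf G_R^{*\prime}(s^*(Q))$ are defined and equal in $\F_R\otimes\F_Q$. It depends only on $(\xi,\xi')$. For two samples of the same bundle it holds with probability $1-o(1)$, both sides being the value of $S$. Now apply~\eqref{e.transfer}.

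(b) By symmetry it suffices to treat $\phi_Q$. Consider the following assertion about $(\xi,\xi')$: for each coordinate $\mathsf G_{Q,i}$ of $\mathsf G_Q$, there are matrices $\tau$ and $v$ over $\F_q$ such that $\tau s'(A)=0$ and the equation
\begin{equation}\label{e.identity}
\mathsf G_{Q,i}(s')=F_Q(\tau s')+vs'
\end{equation}
holds at $R_1,\dots,R_m$, with non-zero denominators. For two samples of the same bundle this holds with probability $1-o(1)$. Indeed, outside a negligible event $h^1(M-A)=0$ and $M-A$ satisfies $(\star_Q)$, and then~\eqref{e.identity} can be solved identically. By~\eqref{e.transfer}, the assertion holds for $(\xi,\xi')$ with probability $1-o(1)$.

For fixed $L$, $L'$ and $Q$, there are at most $kq^{T_2^2}$ triples $(i,\tau,v)$. If~\eqref{e.identity} is not an identity of rational sections, it holds at all of $R_1,\dots,R_m$ with probability at most $2^{-m}$. By the choice of $m$, we may assume that~\eqref{e.identity} is an identity. So with probability $1-o(1)$, the principal part of every $\mathsf G_{Q,i}(s')$ is supported outside $A$ and lies in $\Pi_Q(M'-A)$. By Markov's inequality, with probability $1-o(1)$ over $(L,L',Q)$ this holds for at least half of all $A$. As $M'$ is independent of $Q$, Lemma~\ref{lem:poles} shows that each of the $k$ coordinates has at most $r_0$ poles.

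(c) The bundles $L$ and $L'$ share the sample $\xi_1$, so $s^*(Q_i)=s^{*\prime}(Q_i)$. Hence the value of $\psi_R$ on $R\times Q_i$ is $\mathsf G_R^{*\prime}(s^{*\prime}(Q_i))$. Since $L'$, $R$ and $Q_i$ are independent, this is defined and equal to the value of $S'$ outside an event of negligible probability.
\end{proof}

\subsection*{Proof of~\eqref{e.goal}}
Call $(L,L',Z)$ \emph{good} if the $Q_i$ are distinct and the conclusions of Lemma~\ref{lem:fake} hold for all but a fraction $10^{-3}$ of the pairs $(R,Q)$. This has probability $1-o(1)$.

Given $Z$, the bundle $L'$ is uniform on the set $\mathcal C(Z)$ of bundles compatible with $Z$. For fixed places these sets partition the bundles under consideration into at most $q^{t_1}$ parts, with $t_1$ moderate. So $\mathcal C(Z)$ has density at least $q^{-t_1}/8$ in $\Pic^{g-1}$ with probability at least $3/4$. We can therefore fix $L$ and $Z$ such that the good $L'$ have density at least $q^{-t_1}/16$.

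For each good $L'$, apply Lemma~\ref{lem:glue}, replacing by $0$ those $\phi_Q$ and $\psi_R$ which are undefined or have more than $r$ poles. We obtain a rational section $\Psi_{L'}$ of $M'\boxtimes M^*$ whose polar divisor has bidegree at most $(r,r)$. By Lemma~\ref{lem:count}, this polar divisor is the same divisor $\Gamma$ for all $L'$ in a set $\Sigma$ of density at least $q^{-t}$, with $t$ moderate.

At most $r$ of the fibers $X\times Q_i$ lie in $\Gamma$. After renumbering, those with $i\le m'=T_2+r$ do not. For these $i$, the restriction of $\Psi_{L'}$ to $X\times Q_i$ has at most $r$ poles. By Lemma~\ref{lem:fake}(c), it agrees with $S'$ on $R\times Q_i$ for at least a third of all $R$. Hence
\begin{equation}\label{e.columns}
\Psi_{L'}|_{X\times Q_i}=S'|_{X\times Q_i}\qquad(1\le i\le m').
\end{equation}

Let $X_K$ be the generic fiber of the first projection, and set $n=km'$. Let $E$ be the image of the evaluation map
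\[
H^0\big(X_K,M^*+\Gamma|_{X_K}\big)\longrightarrow\bigoplus_{i\le m'}K\otimes\F_{Q_i}=K^n .
\]
The space $E$ does not depend on $L'$, and $\dim_KE\le T_2+r<n$. For $L'\in\Sigma$, the coordinates of the right sides of~\eqref{e.columns} are $n$ sections of $M'+Q_1+\dots+Q_{m'}$. They are linearly independent over $\F_q$ by~\eqref{e.basis}, and they define a point of $\mathbb P(E)$ by~\eqref{e.columns}. Lemma~\ref{lem:gon} now shows that $\gamma$ is moderate.

Thus $\gamma\le(k/\eta)^C$ for an absolute constant $C$, that is, $\eta\le k\gamma^{-1/C}$. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:appl}}\label{sect:appl}

We may again assume that $g$ is large.

\smallskip
(a) Since $m>g$, we have $h^1(M)=0$ and $\deg M=g-1+m$. All but a negligible proportion of the points of $X(\F_{q^r})$ have degree $r$, so we may work with a random place $P$ of degree $r$. Apply Lemma~\ref{lem:mix}(a) with $\fm=0$ to the indicator function of a point. By Cauchy--Schwarz, the law of $M-P$ is within $(g^7q^{-r}|J|)^{1/2}$ of the uniform law on $\Pic^{g-1+m-r}$. This is negligible, as $|J|\le(1+\sqrt q)^{2g}\le q^{2.6g}$. The orbit imposes $\min(m,r)$ conditions exactly when $h^0(M-P)=\max(m-r,0)$. Now apply Theorem~\ref{thm:main}, noting that $p(i,0)=p(0,i)=(\infty)_q/(i)_q$.

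\smallskip
(b) Take $a=r+1$ and $b=g-d+r$ in Theorem~\ref{thm:main}. The error is $O(\gamma^{-c/2})$, while $p(a,b)\ge(\infty)_q\,\gamma^{-c/4}$.

\smallskip
(c) Two representations are equivalent if they differ by left and right multiplication by elements of $\mathrm{GL}_d(\F_q)$. The equivalence classes correspond bijectively to the line bundles $L\in\Pic^{g-1}$ with $h^0(L)=0$; see~\cite[Proposition 3.1]{Bea} and~\cite{Ish}. Take $a=b=0$ in Theorem~\ref{thm:main}, and use $\gamma\ge d-1$ and $g\le d^2$. \qed

\end{document}
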